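\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Pro}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Pp}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\title{Arbitrary Hodge structures in $\phi^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

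\begin{document}
\begin{abstract}
The periods of primitive graphs in $\phi^4$ theory were once expected to be multiple zeta values. Brown and Schnetz found a K3 surface at eight loops, and later computations of $c_2$-invariants suggested that only a sparse list of geometries is compatible with vertex degrees at most four. We prove that every simple Hodge structure in the cohomology of a smooth variety over $\Qb$ occurs, up to a Tate twist, in the motivic period of a primitive $\phi^4$ graph. The integrals are the physical ones, in exactly four dimensions and without numerators. The main step is to show that repeated double triangle expansions can replace vertices of higher degree.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Periods of $\phi^4$ graphs}
A connected graph $G$ with $N_G$ edges and $h_G$ loops is \emph{primitive} if $N_G=2h_G$, and $N_\gamma>2h_\gamma$ for its non-empty proper subgraphs $\gamma$. It is a \emph{$\phi^4$ graph} if no vertex has degree greater than four. The period of a primitive graph is
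\begin{equation}\label{IG}
I_G=\int_{\alpha_e\geq0}\frac{\Omega}{\Psi_G^2}\ ,\qquad \Psi_G=\sum_{T}\prod_{e\notin T}\alpha_e\ ,
\end{equation}
where $T$ runs over spanning trees and $\Omega$ is the projective volume form. For $\phi^4$ graphs these numbers are scheme-independent contributions to the beta function, and one would like to know what kind of numbers they are.

The first evaluations gave multiple zeta values \cite{BK}. Belkale and Brosnan \cite{BB} showed that the point counts of the hypersurfaces $\Psi_G=0$, for unrestricted $G$, generate those of all schemes after a localization. Brown and Schnetz \cite{K3} then found a K3 surface in the $c_2$-invariant of a primitive $\phi^4$ graph, and Brown and Doryn \cite{BD} proved that its integrand gives a cohomology class which is not of Tate type. Surveys of $c_2$-invariants \cite{Mod,Geom} found few geometries of small dimension in $\phi^4$ and no curves at all, although curves appear for graphs of higher degree. Partly for this reason, Panzer and Schnetz \cite[\S1.3]{PS} expect the $\phi^4$ periods to span a very small part of the space of periods of primitive graphs.

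\subsection{The Hodge structure of a period}
Bloch, Esnault and Kreimer \cite{BEK} wrote \eqref{IG} as the pairing of a class $\omega_G$ in a mixed Hodge structure $H_G$ with a functional $\sigma_G$. Most of $H_G$ may be irrelevant to this pairing. Let $M(I_G)$ be the smallest mixed Hodge substructure whose complexification contains $\omega_G$, divided by its largest substructure killed by $\sigma_G$. It is a subquotient of the Hodge realization of every motive which has the motivic version of $I_G$ \cite{Cosmic} among its periods.

\begin{defn}
A simple Hodge structure $S$ \emph{occurs in} $I_G$ if some Tate twist $S(k)$ is a subquotient of $M(I_G)$.
\end{defn}

The distinction between $H_G$ and $M(I_G)$ is the whole difficulty. Every graph is a minor of a primitive $\phi^4$ graph, so the bound on the degrees is no constraint once arbitrary numerators and powers of $\Psi_G$ are allowed \cite{BrFeyn,Cosmic}. The theory itself supplies only one form for each graph.

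\subsection{Results and contents of the paper}
\begin{thm}\label{main}
Let $S$ be a simple subquotient of the cohomology of a smooth variety over $\Qb$. Then $S$ occurs in $I_G$ for some primitive $\phi^4$ graph $G$.
\end{thm}

Thus every elliptic curve over $\Qb$ occurs in $\phi^4$, as does the Hodge structure of Ramanujan's cusp form. So does every abelian surface over $\Qb$ with Mumford--Tate group $\mathrm{GSp}_4$. Consequently, iterated extensions of tensor products of elliptic and modular motives do not account for all motivic $\phi^4$ periods. Most of the work goes into the following statement.

\begin{thm}\label{reduction}
A simple Hodge structure which occurs in the period of a primitive graph also occurs in the period of a primitive $\phi^4$ graph.
\end{thm}

In \S2 we set up the Galois action on integrals. In \S3 we study the graphs obtained from one triangle by repeated double triangle expansions. Their periods are the integrals of a fixed function $R$ against a family of polylogarithms, and we prove that this family is dense. Suppose that $S$ occurs in none of these periods. In \S4 we use density to remove the domain of integration from this hypothesis. In \S5 we use the real structure on cohomology to remove the particular choice of form. It follows that $S$ does not occur in the leading asymptotic coefficient of $R$, which is the period of a graph with vertices of higher degree. This gives theorem \ref{reduction} in \S6. In \S7 we apply the same results to many triangles at once and conclude, as in \cite{BB}, with Mn\"ev's theorem.

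\section{Galois conjugates of integrals}
A \emph{variation} is an admissible graded-polarizable variation of mixed $\Q$-Hodge structure. A \emph{Hodge module} is an algebraic mixed Hodge module \cite{Saito}. Sections and $\D$-linear maps refer to the underlying complex algebraic $\D$-modules. The groups $\Hom_\D$ and $\Ext^1_\D$ between Hodge modules carry mixed Hodge structures.

\subsection{Good classes}
Let $\G$ be the group of complex points of the Tannaka group of graded-polarizable mixed $\Q$-Hodge structures. Let $\G_0$ be the normal subgroup acting trivially on the \emph{Hodge--Tate} structures, that is, on iterated extensions of the $\Q(k)$. Both theorems are trivial for $S=\Q(k)$, so we fix a simple $S$ which is not of this form.

\begin{defn}
A representation of $\G_0$ is \emph{good} if it has no irreducible subquotient in common with $S_\C$. A vector is good if it generates a good representation. A function on $\G$ is good if its restriction to $\G_0$ is a matrix coefficient of a good representation.
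\end{defn}

For simple $S'$, the Hodge structure $\Hom(S,S')^{\G_0}$ is of Tate type. Hence a mixed Hodge structure is good if and only if no $S(k)$ is a subquotient of it. Since $S$ is polarizable, the dual of a good representation is good.

Let $\I\subset\Oo(\G_0)^\vee$ be the ideal annihilating all good representations. A vector $x$ is good if and only if $\I x=0$, and a function $g\mapsto\lambda(gx)$ is good if and only if $\lambda(\I x)=0$. It is enough to test on those $u\in\I$ which are homogeneous for conjugation by the cocharacter of $\G$ given by Deligne's splitting of the Hodge filtration. Such a $u$ shifts the Hodge filtration by a fixed amount.

The argument for the next lemma is that of D'Addezio and Esnault \cite{DE}.

\begin{lem}\label{embed}
(i) Every subquotient of the $\D$-module of a Hodge module is a quotient of such a $\D$-module, and also a submodule of one. The same holds for variations.

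(ii) Every finite-dimensional representation of $\G_0$ embeds in the complexification of a mixed Hodge structure.
\end{lem}
\begin{proof}
By duality it suffices to treat quotients in (i). A simple subquotient is a direct summand of a pure module. Let $0\to J_0\to J\to J_1\to0$ be exact, with $J_0$ a summand of $A_0$ and, by induction, $J_1$ a quotient of $A_1$. The universal extension $A$ of $A_1$ by $\Ext^1_\D(A_1,A_0)^\vee\otimes A_0$ is given by a Hodge class. It underlies a Hodge module, because $\Ext^2$ vanishes for mixed Hodge structures. Then $A\oplus A_0$ maps onto $J$. Part (ii) holds because normal subgroups are observable.
\end{proof}

\subsection{Unipotent coefficients}\label{unip}
Let $U=\Pro^1\setminus\{0,1,\infty\}$, and let $\mathbb T$ be a product of copies of $U$ and $\mathbb G_m$. Take the tensor product of one algebra $\C\langle e_0,e_1\rangle$ for each factor $U$ and one algebra $\C[\eps]$ for each factor $\mathbb G_m$. Let $\U$ be the trivial bundle with this fibre. Its connection is left multiplication by the sum of the forms $e_0\frac{dz}{z}+e_1\frac{dz}{z-1}$ and $\eps\frac{dh}{h}$. The quotients $\U_r$ in degrees $\leq r$ underlie Hodge--Tate variations, in which $F^{-k}$ is the part of degree $\leq k$ \cite{HZ}.

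Let $X$ be smooth and affine of dimension $n$, with a variation $V$ and a map to $\mathbb T$. For a unipotent connection $E$ on $\mathbb T$ put
$$H(V\otimes E)=H^n(X,V\otimes E)\ .$$
This functor of $E$ is right exact. Every $E$ has a presentation by sums of the $\U_r$, and all $\D$-linear maps between Hodge--Tate variations are $\G_0$-invariant. Therefore \emph{$\G_0$ acts on $H(V\otimes E)$, compatibly with all morphisms of connections $E\to E'$}. The same holds if $\mathbb T$ has factors $\mathcal M_{0,5}$. It also holds, as does the next lemma, if $X=U$ and $V$ is a Hodge module, with $H^0$ and $H=H^1$ its de Rham cohomology.

If $E$ is the quotient of $\U$ by a homogeneous left ideal, let $\Lambda(E)$ be the $n$-th hypercohomology of the logarithmic de Rham complex of $V\otimes E$ on a good compactification. No completion is taken. So the image in $H(V\otimes E)$ of an element of $\Lambda(E)$ is represented by a finite sum of algebraic forms times words.

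\begin{lem}\label{poly}
The map $\Lambda(\U)\to\Lambda(E)$ is surjective. If $\xi\in\Lambda(\U)$ and $u\in\I$ is homogeneous, there is $\xi'\in\Lambda(\U)$ which equals $u\xi$ in $H(V\otimes\U_r)$ for all $r$.
\end{lem}
\begin{proof}
The subcomplex $F^{-k}$ involves only words of bounded degree. When it is filtered by the degree, its graded pieces compute groups $F^jH^i(X,V)$, which vanish for $i>n$. The same is true with coefficients in the ideal, and surjectivity follows. For all large $r$, the hypercohomology of $F^{-k}$ with coefficients in $\U$ equals $F^{-k}H(V\otimes\U_r)$. The second claim follows, since $u$ shifts $F$ by an amount independent of $r$.
\end{proof}

\subsection{Lifts of integrals}\label{lifts}
Consider an absolutely convergent semi-algebraic integral $\int_\sigma\omega$. Cut $\sigma$ into pieces and resolve singularities over $\R$. We can then assume that $\omega$ is regular off a simple normal crossing divisor in a smooth projective variety, and that $\sigma$ is a union of real components of the complement. Let $B$ be the union of the components of the divisor which meet $\overline\sigma$. Convergence means that $\omega$ has no pole along $B$. Removing the other components, and an ample divisor without real points, leaves an affine variety $Y$.

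The \emph{lift} of the integral is the matrix coefficient $g\mapsto\langle\sigma,g\omega\rangle$ of $H^n(Y,B)$. By functoriality of relative cohomology on common refinements, it is independent of the choices, additive, multiplicative, and invariant under semi-algebraic changes of variables. The lifts of the volumes of spheres and simplices are constant on $\G_0$. If $S$ does not occur in $I_G$ then the lift of $I_G$ is good.

The converse also holds for $I_G$, as we explain in \S\ref{highdegree}; until then we only use goodness.

A \emph{motivic function} on an open set $\sigma\subset X(\R)$ is a triple $(V,\omega,\gamma)$, consisting of a variation on $X$, an algebraic section, and a flat covector on $\sigma$. Its value at $x$ is the function $g\mapsto\gamma(g\omega(x))$ on $\G$. By generic local triviality, the lifts in a semi-algebraic family of convergent integrals are the values of a motivic function, off a proper Zariski closed set. The next lemma shows that only the values matter.

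\begin{lem}\label{rigid}
If the values of $(V,\omega,\gamma)$ vanish on a connected open set, then $\gamma$ annihilates there the subvariation generated by $\omega$.
\end{lem}
\begin{proof}
At a Hodge-generic point $x$, the substructure generated by $\omega(x)$ is killed by $\gamma$. It extends to a subvariation on a finite cover \cite{Andre}. There are only countably many rational subspaces of a fibre. So one such subvariation contains $\omega(x)$ for a Zariski dense set of $x$, and hence contains $\omega$. The intersection of its translates under the covering group descends to $X$.
\end{proof}

Now let $X$ be affine, $\sigma$ an oriented union of components of $X(\R)$, and $\omega$ a top form with values in $V$. \emph{Regulators} are units $h_1,\dots,h_k$ on $X$, positive and bounded on $\sigma$, whose product tends to zero at infinity in $\sigma$. They exist after removing a divisor without real points. For each algebraic top form $\eta$, the integral $\int_\sigma\gamma(\eta)h^\eps$ continues meromorphically in $\eps=(\eps_1,\dots,\eps_k)$ \cite{Atiyah}. It vanishes on exact forms, and near $\eps=0$ it has a denominator independent of $\eta$. Regard $h^\eps$ as the section $1$ of $\U$ on $\mathbb G_m^k$, in the spirit of \cite{BDu}. If $g(\omega h^\eps)=\sum\eps^a\eta_ah^\eps$ in cohomology, put
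$$\int^g\omega h^\eps=\sum_a\eps^a\int_\sigma\gamma(\eta_a)h^\eps\ .$$
We write $\CT$ for the constant term. For $g\in\G_0$, the definition extends to integrands multiplied by a period function of a unipotent connection. By \S\ref{unip} the result depends on that function only, and not on the connection which represents it.

Suppose that a motivic function depends on one small variable $t>0$. Write the term of exponent zero in the expansion of $\omega$ as $t^N\omega_0$. Here $\omega_0$ lies in the unipotent limit mixed Hodge structure $\psi_tV$. We call $g\mapsto\gamma(Ng\omega_0)$ the \emph{logarithmic coefficient}.

\begin{prop}\label{calculus}
(i) For a convergent algebraic integral, $\int^g\omega h^\eps$ is a power series whose constant term is the lift.

(ii) If a convergent integral is fibred over a base, its lift is $\CT\int^g$, taken over the base, of the motivic function of the fibre integrals.

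(iii) If the integrals of the absolute values in a family stay bounded as $t\to0$, then its logarithmic coefficient is zero.
\end{prop}
\begin{proof}
(i) The form $\omega h^\eps$ defines a class in $H^n(Y,B;\U_r)$. Since $Y$ is affine, the $\eta_a$ can be chosen regular on $Y$, and $\eta_0$ represents $g\omega$.

(ii) Shrink the base so that the family is locally trivial. Use regulators $h$ along the fibres and $h'$ on the base. By (i) we may take the constant term in $\eps$ first. Let $V'$ be the top direct image of a sufficiently long truncation of $h^\eps$, with the covector given by $\CT$ of the fibre integral. By (i) it represents the motivic function in question. The Leray isomorphism identifies the top cohomology upstairs with the top cohomology of the base with coefficients in $V'\otimes h'^{\eps'}$. It is $\G$-equivariant. It matches the two functionals by Fubini's theorem for large $\eps,\eps'$ and analytic continuation.

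(iii) Let $\Theta$ be the integrand times $dt/t$, over $0<t<t_0$, and take $h_1=t$. Then $\int|\Theta|t^{\eps_1}=O(1/\eps_1)$. So $\Theta$ has at most simple poles along $B$. They lie on components $B_i$ where $t=0$, no two of which meet on $\overline\sigma$. Removing the zeros of a sum of squares makes the $B_i$ disjoint. Then $\Theta=\sum\Theta_i$, where $\Theta_i$ has a pole on $B_i$ only.

Extend the residue of $\Theta_i$ to a form $\beta_i$ on $Y$ which vanishes on the other components of $B$. Let $a_i$ be the vector of orders of $h$ along $B_i$, so that $a_{i1}>0$. The exact form $d(\beta_ih^\eps)$ shows that $(a_i\cdot\eps)\Theta_ih^\eps$ is cohomologous to a regular form. Hence, after the other $\eps_j$ are set to zero, $\int^g\Theta h^\eps$ has at most a simple pole in $\eps_1$. By (ii) and the residue morphism to $\psi_tV(-1)$, its polar part is a non-zero multiple of $\gamma((\eps_1+N)^{-1}g\omega_0)$.
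\end{proof}

\section{Double triangles}
\subsection{Completed graphs}
A \emph{completed graph} $\Gamma$ has an integer weight $\nu_{ab}$, possibly negative, on each pair of distinct vertices, with $\sum_b\nu_{ab}=4$ for all $a$. Place three vertices at $0$, at a unit vector $e\in\R^4$, and at $\infty$. With $x_{ab}=x_a-x_b$, let
$$P(\Gamma)=\int\prod_{a,b\neq\infty}(x_{ab}^2)^{-\nu_{ab}}\ ,$$
where the product is over unordered pairs and the remaining vertices range over $\R^4$. The choice of the three vertices is immaterial, by a conformal change of variables \cite{Census,BS}. We call $\Gamma$ \emph{good} if $P(\Gamma)$ converges and its lift is good.

Let $G=\Gamma\setminus\infty$, which determines $\Gamma$. For a set $A$ of vertices put $d(A)=2|A|-\nu(A)$, where $\nu(A)$ is the total weight inside $A$. Then $d(G)=2$. By power counting \cite{Wein,BS}, $\Gamma$ converges if and only if
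\begin{equation}\label{conv}
d(A)\geq3\quad\hbox{for all }A\subsetneq G\hbox{ with }|A|\geq2\ ,
\end{equation}
and powers of logarithms of distances do not affect convergence. When the weights in $G$ are non-negative, \eqref{conv} says that $G$ is primitive.

\begin{lem}\label{position}
For primitive $G$, the lifts of $I_G$ and $P(\Gamma)$ are proportional on $\G_0$.
\end{lem}
\begin{proof}
Let $G$ have $n+1$ vertices, one of them at the origin. Integrate $(\sum_e\alpha_ex_e^2)^{-2n}$ over the product of the simplex and the sphere $S^{4n-1}$. A linear change of the $x$, followed by $\alpha_e\mapsto1/\alpha_e$, turns this into $I_G\operatorname{vol}(S^{4n-1})$. Rescaling the $\alpha_e$ instead turns it into $P(\Gamma)\operatorname{vol}(S^3)$ times the volume of a simplex.
\end{proof}

\subsection{Slots and their expansions}
We call $0,1,\infty$ \emph{cusps}, and also use them as letters. A word is \emph{reduced} if consecutive letters differ. Put
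$$\theta_0=\frac{dz}{1-z}\ ,\qquad\theta_1=\frac{dz}{z}\ ,\qquad\theta_\infty=\frac{dz}{z(1-z)}\ ,$$
so that $\theta_c$ is regular at $c$. Let $m_c=|\theta_c/dz|^2$. On the upper half-plane $\HH$ define
$$T_cF(z)=\frac1{2\pi}\int_\HH\log\Big|\frac{z-\overline{z'}}{z-z'}\Big|\,F(z')\,m_c(z')\,d^2z'\ ,$$
which solves $-\Delta T_cF=m_cF$. Let $D$ be the Bloch--Wigner dilogarithm, and set
$$F_p=T_{p_1}\cdots T_{p_k}D\qquad\hbox{for }p=p_1\cdots p_k\ .$$

Let $\Pp$ be the space of single-valued multiple polylogarithms on $U$ \cite{BrSV}. It is closed under integration against the $\theta_c$ and $\overline\theta_c$. Its elements grow at most logarithmically, and a $\C$-basis of $\Pp$ is independent over $\C(z,\overline z)$. Each element is a period function of a unipotent connection on $U^2$, restricted to the points $(z,w)=(z,\overline z)$. By induction, $F_p$ is an element of $\Pp$ which is odd under $z\mapsto\overline z$. Therefore $F_p/D$ grows at most logarithmically at the cusps.

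A \emph{slot} in a completed graph consists of a vertex $o$, joined by single edges to four \emph{terminals} $i,j,k,l$, together with one edge $ij$. The terminals have a cross-ratio $z\in\HH$. The three cusps correspond to the three ways of dividing the terminals into pairs. The \emph{letter} of the slot is the cusp of $ij|kl$.

The following construction is an instance of Schnetz's graphical functions \cite{GF}. It amounts to repeatedly inverting the double triangle reduction of \cite{BY}.

\begin{lem}\label{gadget}
Let $p$ be a reduced word which begins with the letter of a slot. There is a graph $W_p$ with non-negative weights, with the same terminals and terminal degrees as the slot and with inner vertices of degree four, whose integral is a constant times $F_p/D$ times that of the slot. Its motivic function is given by a unipotent Hodge--Tate variation on $\mathcal M_{0,5}=\{(z,w)\in U^2:z\neq w\}$.
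\end{lem}
\begin{proof}
Write $p=p_1p'$. Name $k,l$ so that the first letter of $p'$ is the cusp of $ik|jl$. Take $W_{p'}$ for the slot with edge $ik$; if $p'$ is empty, take this slot itself. Add the edge $kj$, make $k$ an inner vertex, and join it to a new terminal $k$. This is $W_p$.

Put $i=0$, $j=e$, $l=\infty$. The slot is then a multiple of $D(z)/\im z$. Describe the new inner vertex by its cross-ratio $z'$, an angle, and its squared distance $\tau$ to the new terminal. Up to a constant, the integral of $W_p$ is
\begin{equation}\label{step}
\frac1{\im z}\int_\HH F_{p'}(z')\,m_\infty(z')\,d^2z'\int_{|z-z'|^2}^{|z-\overline{z'}|^2}\frac{d\tau}{\tau}\ ,
\end{equation}
as required. The slot itself has the form \eqref{step}, with $\im z'$ in place of $F_{p'}$.

Iterating \eqref{step} writes $W_p$, up to factors of the length of a circle, as an integral over a tower of varieties. Each level is defined by
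$$z',w'\notin\{0,1,z,w\},\quad z'\neq w',\quad \tau\notin\{0,\ (z-z')(w-w'),\ (z-w')(w-z')\}\ .$$
As regulators take $r(1-r)$, both for $r=|z-z'|^2/|z-\overline{z'}|^2$ and for $r$ the relative position of $\tau$ in its interval. This is a sequence of fibrations by affine lines with disjoint sections removed. Direct images along it preserve unipotent Hodge--Tate variations, so proposition \ref{calculus} (i) gives the last claim.
\end{proof}

Let $\Gamma_p$ be the result of replacing a slot of $\Gamma$ by $W_p$. It converges if $\Gamma$ does. By \S\ref{lifts}, its lift can be computed on $\G_0$ by inserting the function $F_p$ into the regularized integral over the rest of the graph.

\subsection{A density theorem}
\begin{prop}\label{dense}
For each $c$, the functions $F_q$, with $q$ reduced and not beginning with $c$, span a dense subspace of $L^2_c=L^2(\HH,m_c\,d^2z)$.
\end{prop}
\begin{proof}
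By Hardy's inequality, the space of finite-energy functions which vanish on $\R$ embeds in each $L^2_c$. The adjoint of this embedding is $T_c$. So $T_c:L^2_c\to L^2_{c'}$ is bounded, with adjoint $T_{c'}$.

Let $\Pi_c$ be the orthogonal projection of $L^2_c$ onto the closed span in question. For $c\neq c'$, the operator $T_c$ maps the image of $\Pi_c$ into that of $\Pi_{c'}$, and its adjoint does the reverse. Hence $\Pi_{c'}T_c=T_c\Pi_c$.

Every $\varphi\in C_c^\infty(\HH)$ equals $T_c(-\Delta\varphi/m_c)$, so the two projections with indices other than $c$ agree on $\varphi$. Thus all three projections restrict to a single operator $\Pi$ on test functions, which is symmetric for each of the three measures. For $f=m_c/m_{c'}$ we get
$$\int\Pi(f\varphi)\,\overline{\varphi'}\,m_{c'}=\int\varphi\,\overline{\Pi\varphi'}\,m_c=\int f\,\Pi\varphi\,\overline{\varphi'}\,m_{c'}\ .$$
So $\Pi$ commutes with multiplication by $|z|^2$ and by $|1-z|^2$. These are coordinates on $\HH$, and therefore $\Pi_c$ is multiplication by an indicator function. It fixes $F_\emptyset=D$, which is positive on $\HH$. Hence $\Pi_c=1$.
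\end{proof}

\begin{cor}\label{approx}
Fix a reduced word $p$ and an integer $k$. The odd extension of any $\varphi\in C_c^\infty(\HH)$ is a limit in $C^k(\Pro^1(\C))$ of linear combinations of the $F_{pq}$ with $pq$ reduced.
\end{cor}
\begin{proof}
Let $\alpha_c\in\frac12+\Z$ be at least $-\frac12$. Let $\mathcal E(r,\alpha)$ be the space of odd functions which are locally in the Sobolev space $H^r$ on $U$ and have the following form near each cusp $c$, in a real local coordinate $\zeta$. They are a linear combination of terms $\zeta^a\overline\zeta^b\log^j|\zeta|$, with $a,b\geq0$, $a+b<\alpha_c$ and $j\leq r$, plus $|\zeta|^{\alpha_c}$ times a function in $H^r$ of the cylindrical end.

Elliptic theory on cylindrical ends \cite{LM} shows that $T_c$ maps $\mathcal E(r,\alpha)$ continuously to the space in which $r$ and $\alpha_c$ are both increased by $2$. Indeed the indicial roots on odd functions are the non-zero integers, and $|\theta_c|^2$ supplies a factor $|\zeta|^2$ at $c$.

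We may lengthen $p$ so that it contains each letter many times. Let $c$ be its last letter. Then $T_{p_1}T_{p_2}\cdots T_c$ maps $L^2_c$ continuously to a space $\mathcal E$ with $r$ and $\alpha$ large, and $\varphi$ is the image of a test function. By proposition \ref{dense}, $\varphi$ lies in the closure in $\mathcal E$ of the span of the $F_{pq}$. The coefficients at the cusps are finitely many continuous functionals, and they vanish on $\varphi$. So we can choose approximations on which they vanish too. On such functions the norm of $\mathcal E$ dominates the $C^k$ norm.
\end{proof}

Let $\partial_c$ be the vector field dual to $\theta_c$, which is holomorphic on $\Pro^1$. Given $p$, put $\partial^{(j)}=\partial_{p_j}\cdots\partial_{p_1}$.

\begin{lem}\label{serial}
Let $p$ have length $k$, and let $F$ be a linear combination of the $F_{pq}$ which is of class $C^{2k}$ on $\Pro^1(\C)$. Then $\partial^{(j)}F$ and $\overline\partial{}^{(j)}F$ lie in $\Pp$ for $j\leq k$.
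\end{lem}
\begin{proof}
We use induction on $k$. The function $F'=\partial_{p_1}\overline\partial_{p_1}F$ satisfies the hypothesis for $p_2\cdots p_k$. Suppose that $\partial^{(j)}F\in\Pp$ with $j<k$. Then $\partial^{(j+1)}F=A+\rho B$, where $A,B\in\Pp$ and $\rho(z)$ is a rational function with a pole at the cusp $p_{j+1}$. Applying $\overline\partial_{p_1}$ gives $\partial_{p_{j+1}}\cdots\partial_{p_2}F'$, which lies in $\Pp$. By linear independence $\overline\partial B=0$, so $B$ is constant. Since $\partial^{(j+1)}F$ is bounded, $B=0$. The antiholomorphic case is symmetric.
\end{proof}

\section{From periods to cohomology classes}\label{betti}
For a word $p=p_1\cdots p_k$, let $L_p$ be the connection on $U$ with basis $v_0,\dots,v_k$, where $\nabla v_{j-1}=\theta_{p_j}v_j$ and $\nabla v_k=0$.

Let $X,\sigma,V,\omega,\gamma$ be as in \S\ref{lifts}, with a single regulator $h$. Let
$$(z_1,w_1,\dots,z_m,w_m):X\longrightarrow U^{2m}$$
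be a locally closed embedding such that $w_i=\overline{z_i}$ and $z_i\in\HH$ on $\sigma$. Fix letters $\ell_1,\dots,\ell_m$ and a component $\sigma_0$ of $\sigma$. We assume that
\begin{equation}\label{hyp}
g\longmapsto\CT\int^g\omega\prod_{i=1}^mF_{p_i}(z_i)\,h^\eps\quad\hbox{is good}
\end{equation}
whenever each $p_i$ is a reduced word beginning with $\ell_i$.

\begin{prop}\label{onesided}
There is a variation $V'$ and a $\G_0$-invariant $\D$-linear map $\kappa:V\to V'$, whose kernel is killed by $\gamma$ on $\sigma_0$, such that $\kappa(\omega)v_0$ is good in
$$H\big(V'\otimes(L_{p_1}\boxtimes L_{p_1}\boxtimes\cdots\boxtimes L_{p_m}\boxtimes L_{p_m})\big)$$
for all such words. If $V=\Q$ and $\gamma\neq0$, we can take $\kappa$ to be the identity.
\end{prop}
\begin{proof}
Fix the words and a homogeneous $u\in\I$. Extend each $p_i$ to an infinite reduced word which eventually runs through $0,1,\infty$ cyclically. Let $L$ be the corresponding external product, taken as a direct sum with basis $v_\alpha$, $\alpha\in\mathbb N^{2m}$. Let $\partial^{(\alpha)}$ be the corresponding products of vector fields. The map $v_\alpha\mapsto\partial^{(\alpha)}$ identifies $L$ with the sheaf of differential operators on $U^{2m}$. Write $L[\eps]=\U/\mathfrak a$, and let $\mathfrak a_C$ be the left ideal generated by the elements of $\mathfrak a$ of degree $\leq C$.

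\emph{Step 1: a finite expression.} The residues of $L$ are nilpotent, since every letter recurs with bounded gaps. Hence, over $\C[\eps]_{(\eps)}$, the logarithmic and the meromorphic de Rham complexes of $V\otimes L[\eps]$ are quasi-isomorphic. By lemma \ref{poly}, $\omega\otimes1$ is cohomologous to a $\C[\eps]_{(\eps)}$-linear combination of elements of $\Lambda(\U)$, plus a form with coefficients in some $\mathfrak a_C$. Apply $u$, use the lemma again, and enlarge $C$. We obtain a \emph{finite} sum
\begin{equation}\label{finite}
u(\omega\otimes1)=\sum_\alpha\eta_\alpha(\eps)\,v_\alpha\ ,
\end{equation}
valid with coefficients in every unipotent quotient of $\U/\mathfrak a_C$. The $\eta_\alpha(\eps)$ are algebraic forms, rational in $\eps$ and regular at $0$.

\emph{Step 2: testing.} Let $F=\prod F_i(z_i)$, where $F_i$ is of class $C^{2C}$ and is a linear combination of functions $F_q$ whose words agree with the $i$-th infinite word in the first $C$ letters. Lemma \ref{serial} says that the morphism of connections given by $1\mapsto Fh^\eps$ kills $\mathfrak a_C$. So \eqref{hyp} and \eqref{finite} give
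$$\CT\sum_\alpha\int_\sigma\gamma(\eta_\alpha(\eps))\,\partial^{(\alpha)}F\,h^\eps=0\ .$$
On a resolution, the continuation to $\eps=0$ takes finitely many integrations by parts. The left side is therefore continuous in $F$ for some $C^k$ norm. By corollary \ref{approx} it vanishes for all test functions $F$ on $\HH^m$.

Let $J\subset V$ be the largest subconnection killed by $\gamma$ on $\sigma_0$. The class $\eta$ of $\sum\eta_\alpha(0)v_\alpha$ is a section of the direct image of the $\D$-module $V$. Near a point of $\sigma_0$, integration by parts writes it uniquely as a sum of forms $\eta'_\beta$ times derivatives transverse to $X$. We have shown that the associated distribution is zero. So all the $\gamma(\eta'_\beta)$ vanish, which means that the $\eta'_\beta$ have coefficients in $J$. Since $X$ is affine, $\eta$ lies in the image of $H(J\otimes L)$. Let $L'$ be the finite quotient of $L$ in the statement. It follows that $\I\cdot\omega v_0$ lies in the image of $H(J\otimes L')$. If $V=\Q$, then $J=0$ and we are done.

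\emph{Step 3: making the quotient equivariant.} By lemma \ref{embed} (i), $J$ is the kernel of a $\D$-linear map $\kappa_0$ from $V$ to a variation $V_0$. The subspace $\I\cdot\omega v_0$ is stable under $\G_0$ and killed by $\kappa_0$. So it is killed by the span $\mathcal K\subset\Hom_\D(V,V_0)$ of $\G_0\kappa_0$. Embed $\mathcal K^\vee$ in a mixed Hodge structure $K$, by lemma \ref{embed} (ii). The resulting map $\kappa:V\to K\otimes V_0$ is invariant and independent of the words. Its kernel lies in $J$, and it kills $\I\cdot\omega v_0$.
\end{proof}

\section{Hodge modules on the punctured line}
In this section $M$ is a Hodge module on $U$, with coordinate $x$, and $\omega$ is a section of $M\otimes\Omega^1$. If $H^0(M)=0$, the functor $E\mapsto H(M\otimes E)$ is exact on unipotent connections.

\subsection{From logarithms to rational functions}
\begin{prop}\label{lerch}
Suppose that $H^0(M)=0$ and that $\omega\otimes1$ is good in $H(M\otimes\U_r)$ for all $r$. Then $f\omega$ is good in $H(M)$ for all $f\in\Oo(U)$.
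\end{prop}
\begin{proof}
Let $E$ be the family of connections with basis $v,v'$ and
$$\nabla v=s\frac{dx}{x}\,v\ ,\qquad\nabla v'=t\frac{dx}{x}\,v'+\frac{dx}{1-x}\,v\ .$$
It is an extension of $x^t$ by $x^s$. Over $\C[[s,t]]$ it is pro-unipotent, $H(M\otimes E)$ is free, and $\omega v'$ is good.

\emph{The good subspace is algebraic.} Lift a basis of $H(M)$ to $\Lambda(\U)$, and take its images under $1\mapsto v$ and $1\mapsto v'$. This gives a basis over $\C[[s,t]]$. By comparing Euler characteristics, it is also a basis of the algebraic de Rham cohomology over $\C(s,t)$. By lemma \ref{poly}, each homogeneous $u\in\I$ has a matrix with entries in $\C(s,t)$. So the good subspace $\mathcal N$ is defined over $\C(s,t)$. Its intersection with $H(M\otimes x^s)$ is the good subspace $\mathcal N_s$ there.

\emph{The good subspace is real.} Consider the fundamental solution
$$\Phi(v)=(x^s,0)\ ,\qquad\Phi(v')=\Big(\sum_{n\geq1}\frac{x^{s+n}}{s+n-t}\ ,\ 2\pi i\,x^t\Big)\ .$$
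Its monodromy is $\operatorname{diag}(e^{2\pi is},e^{2\pi it})$ around $0$, and $(a,b)\mapsto(a-b,b)$ around $1$. These matrices define a holomorphic family of local systems $\mathbb E$ over $\C^2$. It has a real structure covering $(s,t)\mapsto(-\overline s,-\overline t)$. The map $\Phi$ identifies $E$ with $\mathbb E$ off the lines $t=s+n$, $n\geq1$.

The groups $H(M\otimes\mathbb E)$ form a vector bundle near the origin, and also off a discrete set of lines on which $s$ or $t$ is constant. Complex conjugation preserves good vectors. So the meromorphic subbundle $\Phi(\mathcal N)$ is real at the origin to all orders, and hence everywhere. The same holds for $\Phi(\mathcal N_s)$.

\emph{The poles of $\Phi$ are not symmetric under conjugation.} The residue of $\Phi(\omega v')$ along $t=s+n$ is $\pm\Phi(x^n\omega v)$. This vector therefore lies in the limit of $\Phi(\mathcal N)$ along that line. Its conjugate lies in the limit of $\Phi(\mathcal N)$ along $t=s-n$, where $\Phi$ is an isomorphism. For all but finitely many $n$, the limit of the algebraic bundle $\mathcal N$ along $t=s-n$ meets $H(M\otimes x^s)$ exactly in $\mathcal N_s$. Hence the conjugate of $\Phi(x^n\omega v)$ lies in $\Phi(\mathcal N_s)$, and so $x^n\omega v\in\mathcal N_s$ for all large $n$.

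The section $\omega$ is killed by a non-zero differential operator. This gives a linear recurrence over $\C(s)$ between the classes $x^n\omega v$, whose extreme coefficients are non-zero polynomials in $s+n$. So these classes are good for all $n\in\Z$. Since $H(M\otimes x^s)$ is free over $\C[[s]]$, we can set $s=0$. The same argument applies to the powers of $1-x$, and the two sets of powers span $\Oo(U)$.
\end{proof}

\subsection{Generation of the cohomology}
A section $a$ of a unipotent Hodge--Tate variation $A$ on $U$ is \emph{of type $p$} if it is the image of $v_0$ under a morphism of connections $L_p\to A$. A section of type $q$ is also of type $qq'$.

\begin{thm}\label{generation}
Let $q$ be a reduced word. Suppose that $\omega a$ is good in $H(M\otimes A)$ whenever $a$ is of type $p$ for some reduced $p$ beginning with $q$. Then $\omega e$ is good in $H(M\otimes E)$ for every algebraic section $e$ of every unipotent connection $E$.
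\end{thm}
\begin{proof}
Let $\mu(M)$ be the number of constituents $S(k)$ in $H^1(M)$ minus their number in $H^0(M)$. It is additive. A simple module either has $H^0=0$, or is a constant module $S'\otimes\Oo$ with $H^0=S'$ and $H^1=S'(-1)^2$. So $\mu\geq0$. If $\mu(M)=0$, then all constituents of $M$ have good cohomology. By duality they also have good cohomology with compact supports.

Let $M_1$ be the Hodge submodule generated by $\omega$. It suffices to prove that $\mu(M_1)=0$. Suppose not. The hypothesis passes to quotients of $M$, so we may assume that the image of $M_1$ in every proper quotient of $M$ has $\mu=0$.

\emph{Case 1: $H^0(M)=0$.} By exactness, $\omega v_0$ is good in $H(M\otimes L_{qq'})$ whenever $qq'$ is reduced. Let $q$ have length $k$. Let $L$ be obtained from $L_q$ by replacing the line spanned by $v_k$ with $\U_r$, where $v_k=1$. Any two of the $\theta_c$ span the logarithmic forms, so the permitted words $q'$ span all words. Hence $L$ embeds in a sum of the $L_{qq'}$, and $\omega v_0$ is good in $H(M\otimes L)$.

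The universal extension of $H(M)\otimes\Oo$ by $M$ is a Hodge module with $H^0=0$, in which every form with coefficients in $M$ has a primitive. Let $M'$ be the result of $k$ such extensions. Integrating by parts $k$ times, $\omega v_0$ is cohomologous to $\omega'v_k$, where $\omega'$ has coefficients in $M'$ and generates a $\D$-module containing $\omega$. By exactness, $\omega'\otimes1$ is good in $H(M'\otimes\U_r)$ for all $r$.

Let $E_r$ be $x^s$ modulo $s^r$, and apply proposition \ref{lerch} to the section $\omega'x^s$ of $M'\otimes E_r$. Let $J$ be the $\D$-module generated by $\omega$. After integration by parts, the proposition shows that $H(J\otimes E_r)$ has good image in $H(M'\otimes E_r)$.

By lemma \ref{embed}, $J$ is the image of some $\varphi\in\Hom_\D(M_2,M_1)$. Let $K$ be the mixed Hodge structure generated by $\varphi$. The morphism $K\otimes M_2\to M_1$ is surjective, as its image contains $\omega$. So the image of $H(J\otimes E_r)$ generates $H(M_1\otimes E_r)$ as a mixed Hodge structure, and the latter also has good image in $H(M'\otimes E_r)$. The kernel of this map is a quotient of $H^0((M'/M_1)\otimes E_r)$, whose dimension is at most the rank of $M'$. Thus $r\mu(M_1)$ is bounded as $r\to\infty$, a contradiction.

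\emph{Case 2: $M$ has a simple constant submodule $M_0$.} By minimality, $M_0=S(k)\otimes\Oo\subset M_1$ and $\mu(M_1/M_0)=0$. The class of the extension is a Hodge class in $\Ext^1_\D(M_1/M_0,\Oo)\otimes S(k)$. It vanishes, because the first factor is dual to $H^1_c(M_1/M_0)$ up to a twist, and so is good. Hence the canonical surjection $M_1\to K\otimes\Oo$, where $K=\Hom_\D(M_1,\Oo)^\vee$, is injective on $M_0$. By minimality it is an isomorphism. Write $\omega=\sum k_i\otimes\rho_i$, with linearly independent forms $\rho_i$ spanning a space $\mathcal R$. The $k_i$ generate $K$. We obtain a contradiction by showing that they are good.

Let $M_u\supset M_1$ be the largest unipotent subconnection of $M$. Then $H(M_u\otimes A)\to H(M\otimes A)$ is injective for unipotent $A$. Embed $M_u$, as a connection, in a unipotent Hodge--Tate variation $B$.

We claim that $\rho\mapsto\rho v_0$ maps $K\otimes\mathcal R$ injectively into $H(B\otimes L_p)$ if $p$ contains each letter often enough. If $\rho v_0$ is exact, there are sections $f_j$ of $B$ with $\nabla f_0=\rho$ and $\nabla f_j=-\theta_{p_j}f_{j-1}$. Work in the canonical trivialization of $B$. The order of the pole of $f_j$ at a cusp $c$ cannot increase with $j$, and a positive order drops when $p_j=c$. So the $f_j$ are eventually constant vectors. From then on, each is obtained from the next by applying a residue of $B$. By nilpotence one of them is zero, and then $\rho=0$. This proves the claim. Fix such a reduced $p$ beginning with $q$.

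On unipotent connections of bounded length, the functor $E\mapsto H(B\otimes E)^\vee$ is represented by the local system $y\mapsto H(B\otimes\U_{r,y})^\vee$, where $\U_{r,y}$ is the truncated local system of paths starting at $y$. This is a Hodge--Tate variation \cite{HZ}. Taking a sum of copies of it, we get a morphism $L_p\to A$ which is injective on $H(B\otimes-)$. Let $a$ be the image of $v_0$. Then $\rho\mapsto\rho a$ maps $K\otimes\mathcal R$ injectively into $H(M\otimes A)$. This map factors through $K\otimes H(A)$, so it is equivariant for the trivial action of $\G_0$ on $\mathcal R$. Since $\omega a$ is good, so are the $k_i$.
\end{proof}

\begin{cor}\label{closure}
In the situation of proposition \ref{onesided}, the class $\kappa(\omega)e$ is good in $H(V'\otimes E)$ for every algebraic section $e$ of every unipotent connection $E$ on $U^{2m}$.
\end{cor}
\begin{proof}
We know that $\kappa(\omega)\prod a_i(z_i)a_i'(w_i)$ is good if $a_i$ and $a'_i$ are both of type $p_i$. Fix $a_1'$ of type $q$, and fix the factors with $i>1$. Let $M$ be the top direct image under the affine map $z_1$ of $V'$ tensored with these fixed factors. Theorem \ref{generation} allows us to take $a_1$ arbitrary. Now fix such an $a_1$ and apply the theorem to $w_1$, with the word $\ell_1$. This makes $a_1'$ arbitrary. Continue with $i=2,\dots,m$. Finally, every $E$ is a quotient of a sum of external products of Hodge--Tate variations.
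\end{proof}

\section{Reduction to $\phi^4$}
\subsection{Collapsing a slot}
Let $\Gamma'$ have a slot with terminals $a_1,a_2,b_1,b_2$ and edge $a_1b_1$, and suppose that $\nu_{a_1a_2}=\nu_{b_1b_2}=0$. Remove the slot, merge $a_1,a_2$ into a vertex $a$, merge $b_1,b_2$ into a vertex $b$, and lower $\nu_{ab}$ by one. The result is a completed graph $\Gamma$, which we call the \emph{collapse} of $\Gamma'$.

\begin{prop}\label{collapse}
Suppose that $\Gamma$ and $\Gamma'$ converge. If all the $\Gamma'_p$ are good, then $\Gamma$ is good.
\end{prop}
\begin{proof}
Put $a_2=0$, $a_1=x$, $b_1=e$, $b_2=\infty$. Let $z\in\HH$ satisfy $|z|=|x|$ and $|1-z|=|x-e|$. Let $f$ be the integrand of $\Gamma'$ without the slot. Let $R(z)$ be its integral over the remaining vertices $y_1,y_2,\dots$, with motivic function $(V,R,\gamma)$. By lemma \ref{gadget} and proposition \ref{calculus} (ii), hypothesis \eqref{hyp} holds with $m=1$ and
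$$\omega=\frac{(z-w)\,R\,dz\,dw}{(1-z)(1-w)}\ .$$

Write $z=t\zeta$ and $w=t/\zeta$, with $|\zeta|=1$ fixed and $t\to0$. Let $f_0$ be the integrand of $\Gamma$ with $a=0$ and $b=\infty$. We claim that
\begin{equation}\label{L1}
\int\big|f-f_0\cdot1_{t<|y_1|<1}\big|\,dy=O(1)\ .
\end{equation}
Divide the domain into Hepp sectors, labelled by trees of clusters. A cluster $A$ contributes $\lambda_A^{\delta(A)}d\lambda_A/\lambda_A$, where $\lambda_A$ is a bounded ratio of scales. The only constraint is that the product of the $\lambda_A$ over the clusters separating $a_1,a_2$ from $b_1,b_2$ is of order $t$.

If $A$ contains at most one terminal, then $\delta(A)$ is a degree of convergence of $\Gamma'$, and is positive. If $A$ separates, then $\delta(A)$ is a degree of convergence of $\Gamma$. It is positive except for the two clusters $\{a_1,a_2\}$ and $\{b_1,b_2\}$, where it is zero. So the contribution to $\int f$ is bounded unless both of these scales are small. In particular it is bounded outside the region where $2t<|y_i|<\frac12$ for all $i$. Inside this region,
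$$f=f_0\big(1+O(t/\min|y_i|+\max|y_i|)\big)\ .$$
The measure $f_0\,dy$ is scale invariant, and $P(\Gamma)$ converges even with logarithms inserted. So the error term, and the change from this region to $t<|y_1|<1$, both contribute $O(1)$. This proves \eqref{L1}.

The subtracted integral is $P(\Gamma)\operatorname{vol}(S^3)\log(1/t)$. Its logarithmic coefficient $c(g)$ is independent of $\zeta$, and on $\G_0$ it is a non-zero multiple of the lift of $P(\Gamma)$. Write $c(g)=\lambda(gk)$, with $k$ in a mixed Hodge structure $K$. By proposition \ref{calculus} (iii),
$$\gamma(NgR_0(\zeta))=\lambda(gk)\qquad\hbox{for all }g\in\G$$
and all $\zeta$ in a small generic arc. Here $R_0$ is a section of the variation $\psi_tV$ on an open subset of the $\zeta$-line. By lemma \ref{rigid}, the covector $(\gamma N,-\lambda)$ kills the subvariation of $\psi_tV\oplus K$ generated by $(R_0,k)$. Multiply this section by $1-\zeta^2$ and take its term of exponent zero at $\zeta=0$. We obtain a vector $(R_{00},k)$, with $R_{00}\in\psi_\zeta\psi_tV$, such that
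\begin{equation}\label{coefficient}
c(g)=\gamma(NgR_{00})\ .
\end{equation}

Apply corollary \ref{closure}, with $\sigma_0$ the chamber adjacent to the arc. It shows that
$$\Big(1-\frac zw\Big)\,\kappa(R)\,t^\eps\zeta^{\eps'}\,\frac{dz\,dw}{zw}$$
is good, to all orders in $\eps$ and $\eps'$. Its iterated residue along $t=0$ and $\zeta=0$ is a non-zero multiple of $\kappa(R_{00})$, which is therefore good. The covector $\gamma$ factors through the invariant map $\kappa$, so \eqref{coefficient} shows that $c$ is good.
\end{proof}

\subsection{Vertices of high degree}\label{highdegree}
\begin{prop}\label{allprimitive}
If the completions of all primitive $\phi^4$ graphs are good, then so are the completions of all primitive graphs.
\end{prop}
\begin{proof}
We use induction on $\sum_v\max(\deg v-4,0)$. Let $G$ be primitive, with a vertex $a$ of degree at least five. Since $\sum_v(4-\deg v)=4$, there are two trivalent vertices $t_1,t_2$.

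Consider the sets $B\subset G\setminus a$ which contain $t_1,t_2$ and have $d(B)=3$. They are closed under union, by \eqref{conv} and the submodularity of $d$. Such a $B$ contains at most two neighbours of $a$. Otherwise $d(B\cup a)\leq2$, which forces $B\cup a=G$ and $\deg a=3$. So $a$ has a neighbour $n_1$ which lies in none of these sets. Let $n_2$ be another neighbour.

Define $G'$ as follows. Split $a$ into $a_1$, joined to $n_1,n_2$, and $a_2$, joined to the other neighbours. Add a vertex $b_1$ joined to $t_1,t_2,a_1$, and a vertex $o$ joined to $a_1,a_2,b_1$. With $b_2=\infty$, the completion $\Gamma'$ has a slot at $o$ whose collapse is the completion of $G$.

We check that $G'$ is primitive. Let $A$ be a minimal set violating \eqref{conv}, so that each of its vertices has at least three neighbours in $A$. Put $B=A\cap(G\setminus a)$.
\begin{enumerate}
\item If $o\in A$, then $a_1,a_2,b_1\in A$, and $d(A)=d(B\cup a)+2-|B\cap\{t_1,t_2\}|\geq3$.
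\item If $A$ contains none of $o,a_1,b_1$, it spans a proper subgraph of $G$, and $d(A)\geq3$.
\item Otherwise $A$ contains $a_1,b_1,n_1,n_2,t_1,t_2$, but not $o$. If $a_2\in A$, then $d(A)=d(B\cup a)+1\geq3$. If not, then $d(A)=d(B)-1\geq3$ by the choice of $n_1$.
\end{enumerate}
So there is no such $A$. The graphs $\Gamma'_p\setminus\infty$ are therefore primitive, and the sum in the induction is smaller by one for each of them. Proposition \ref{collapse} completes the proof.
\end{proof}

Proposition \ref{allprimitive} is the form of theorem \ref{reduction} which is needed for theorem \ref{main}. Theorem \ref{reduction} as stated then follows from theorem \ref{main}, because the simple subquotients of $H_G$ are Tate twists of simple subquotients of the cohomology of smooth varieties over $\Qb$. In particular, no converse to the implication at the start of \S\ref{lifts} is used in the proofs. Such a converse holds for the family of all primitive graphs, in the sense that some lift fails to be good for every $S$ as in theorem \ref{main}; we do not claim it for an individual graph.

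\subsection{Many slots on one edge}
Let $ab$ be an edge of a primitive graph, and $c$ a third vertex. Consider the slot with terminals $a,b,c,\infty$ and edge $c\infty$. To \emph{dress} $ab$ is to lower $\nu_{ab}$ by one and attach one of the graphs $W_p$ for this slot. Up to a constant, this multiplies the integrand by $F_p(z)/\im z$, where $z$ is the shape of the triangle $abc$ with $a=0$ and $b=1$. This factor grows at most logarithmically. So every edge can be dressed any number of times without destroying convergence.

\begin{prop}\label{dressed}
If the completions of all primitive graphs are good, then so are the completions of all dressed primitive graphs.
\end{prop}
\begin{proof}
Let the edge $e$ be dressed $k_e$ times, and use induction on $\sum\max(k_e-1,0)$. If this is zero, the weights away from $\infty$ are non-negative, so the dressed graph is itself primitive.

Otherwise let $k_{ab}\geq2$. Remove the edge $ab$ from the underlying graph. Add a path $a,b_1,a_1,b$, and a vertex $o$ joined to these four vertices. The inserted graph is the wheel with four spokes minus a rim edge. Its integral is a finite multiple of $1/x_{ab}^2$, so the new graph is primitive. Move the dressings of $ab$ to the edges $a_1b$ and $ab_1$, at least one to each.

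The completion $\Gamma'$ has a slot at $o$, with $a_2=a$ and $b_2=b$. The two newly dressed edges have total weight $2-k_{ab}$, so the collapse of $\Gamma'$ is the given graph. Each $\Gamma'_p$ is the completion of a dressed primitive graph with a smaller sum. Apply proposition \ref{collapse}.
\end{proof}

\section{Null configurations}
We now prove theorem \ref{main}. Suppose that $S$ occurs in the period of no primitive $\phi^4$ graph. By lemma \ref{position} and propositions \ref{allprimitive} and \ref{dressed}, all dressed primitive graphs are good.

For a function field $\mathbb K$ over $\Qb$, let $H^n(\mathbb K)$ be the direct limit of the cohomology of its smooth models. Let $d$ be the smallest dimension of a smooth connected variety $Y_0$ over $\Qb$ whose cohomology is not good. By the Gysin sequence we can take $Y_0$ affine. By the Lefschetz hyperplane theorem and the Gysin sequence again,
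\begin{equation}\label{bad}
\hbox{the image of }H^d(Y_0)\to H^d(\Qb(Y_0))\hbox{ is not good.}
\end{equation}

\subsection{The variety of distances}
Let $\nu\geq6$ be even. Let $Y$ be the projective closure of the set of matrices $(x_{ij}^2)$, for $x_1,\dots,x_\nu\in\C^4$, and put $n=\dim Y$. These matrices have rank at most $6$. Let $\mathcal A\subset\Qb(Y)$ be the ring generated by the ratios $x_{ij}^2/x_{kl}^2$.

\begin{lem}\label{allforms}
There is a non-zero rational $n$-form $\omega$ on $Y$ such that $f\omega$ is good in $H^n(\Qb(Y))$ for all $f\in\mathcal A$.
\end{lem}
\begin{proof}
Let $G$ be the wheel with $\nu$ vertices. Put two vertices at $0$ and $e$, and divide by the remaining group $O(3)$. As coordinates take the scalar products of all the vectors with four of them, including $e$. The measure is then a constant times the Gram determinant of these four, raised to the power $(4-\nu)/2$. Since $\nu$ is even, the integrand of $G$ descends to a rational form $\omega$ on $Y$.

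Dress every edge once for each choice of the third vertex. Let $X\subset U^{2m}$ be a sufficiently small open subset of the Zariski closure of the set of shapes $(z_i,\overline{z_i})$ of real configurations. Since $G$ is connected, every ratio of squared distances is a Laurent monomial in the $z_iw_i$ and the $(1-z_i)(1-w_i)$. So $X$ is generically finite over $Y$. Hypothesis \eqref{hyp} holds with $V=\Q$ for the form $\omega/\prod(z_i-w_i)$. Apply corollary \ref{closure} with $E=\Oo$ and $e=f\prod(z_i-w_i)$, and take the trace to $Y$.
\end{proof}

\subsection{A stratum which dominates $Y_0$}
We use Mn\"ev's theorem in Lafforgue's form \cite[Th\'eor\`eme I.14]{Laf}. For every affine scheme $\mathcal Y$ of finite type over $\Z$, there is a rank three matroid whose space of realizations in $\Pro^2$, modulo $\mathrm{PGL}_3$, is an open subset of $\mathcal Y\times\mathbb A^k$ which maps onto $\mathcal Y$. Choose $\mathcal Y$ so that $Y_0$ is a connected component of $\mathcal Y_{\Qb}$.

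Take one vertex for each point of the matroid and one for each line through two of its points, repeating a line if necessary to make $\nu$ even. Let $Z^\circ\subset Y$ be the locus where $x_{ij}^2=0$ exactly when $i,j$ are two points, two lines, or an incident point and line.

A matrix in $Z^\circ$ has the form $\left(\begin{smallmatrix}0&Q\\Q^T&0\end{smallmatrix}\right)$, so $Q$ has rank at most three. By the pattern of zeros, its rows form a realization of the matroid. Conversely, a realization gives null vectors $X_i\in\C^3\oplus(\C^3)^\vee$. Scale them so that $X_i\cdot X_\infty=1$ for a general null vector $X_\infty$. The null vectors with this normalization form a copy of $\C^4$, on which $x_{ij}^2=-2X_i\cdot X_j$. So $Z^\circ$ maps onto the realization space, and some irreducible component $Z$ of $Z^\circ$ dominates $Y_0$. Since $Z$ is closed in a torus, the regular functions on $Y_0$ pull back to Laurent polynomials in the coordinates which do not vanish on $Z$.

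\subsection{An iterated residue}
Choose irreducible varieties $Y=Z_0\supset Z_1\supset\dots\supset Z_j=\overline Z$, each a component of the zero locus of a coordinate on the preceding one. Choose successive discrete valuations along this chain. The last residue field is finite over $\Qb(Z)$. It has a transcendence basis over $\Qb(Y_0)$ consisting of ratios of coordinates. Extend to it the lexicographic monomial valuation in this basis.

The composite is a valuation $v$ of $\Qb(Y)$ with value group $\Z^{n-d}$, whose residue field $\mathbb K$ is finite over $\Qb(Y_0)$. By construction, the values of the units of $\mathcal A$ have finite index. The monoid $v(\mathcal A\setminus0)$ contains them and generates the value group, so it equals the value group. Let $\overline{\mathcal A}$ be the ring of residues of the $f\in\mathcal A$ with $v(f)\geq0$. It follows that $\overline{\mathcal A}$ has fraction field $\mathbb K$. It also contains $\Oo(Y_0)$.

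Multiplying $\omega$ by an element of $\mathcal A$ of suitable value, we can assume that it has logarithmic poles along $v$, with a non-zero iterated residue $\eta$. The residue $H^n(\Qb(Y))\to H^d(\mathbb K)(d-n)$ is a morphism of Hodge structures, and sends $f\omega$ to $\overline f\eta$. By lemma \ref{allforms}, all the forms in $\overline{\mathcal A}\eta$ are good. Their traces to $\Qb(Y_0)$ form a non-zero $\Oo(Y_0)$-module of rational $d$-forms. This module contains $\varphi\,\Omega^d(Y_0)$ for some $\varphi\neq0$.

The right $\D$-module $\Omega^d(Y_0)$ is simple, and Lie derivatives of top forms are exact. So the classes in $\varphi\,\Omega^d(Y_0)$ span $H^d(Y_0)$. This contradicts \eqref{bad}, and theorem \ref{main} is proved. \qed

\subsection{Discussion}
The last section of \cite{K3} asks whether the part of the graph motive which carries a $\phi^4$ period could still be mixed Tate. Theorem \ref{main} shows that, up to Tate twists, there is no restriction at all on its simple constituents. The theorem has the following limits.
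\begin{enumerate}
\item It concerns the Hodge realization, so it does not detect fields of definition. Transcendence statements about the numbers $I_G$ would require the period conjecture.
\item The proof gives no bound on the loop order or on the twist, and the graphs need not be planar.
\item It does not contradict the observed absence of curves among $c_2$-invariants of $\phi^4$ graphs \cite{Mod,Geom}. That invariant is unchanged by double triangle expansions \cite{K3}, and these are exactly the operations from which the proof extracts new constituents.
\item It does not determine the vector space spanned by the motivic $\phi^4$ periods, and it leaves open the conjecture of \cite{PS} that this space is stable under the Galois coaction.
\end{enumerate}

\end{document}
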